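\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tb}{{\bar\tau}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
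\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Heights and Mordell--Weil ranks in $p$-adic Lie extensions]{On $p$-adic heights and Mordell--Weil ranks of CM abelian varieties in $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a CM abelian variety over an arbitrary number field, ordinary at $p$. We show that in every $p$-adic Lie extension containing its division tower, commutative or not, the Mordell--Weil rank of $A$ is smaller than the degree by a power. Nothing is assumed about Selmer groups, $\mu$-invariants or Tate--Shafarevich groups. The proof combines a reciprocity law with a lower bound for the rank of a $p$-adic height pairing, which holds over every number field and at every prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Explicit reciprocity laws for Lubin--Tate groups, recently revisited by Sano and Venjakob \cite{SV}, turn local cup products into logarithms. Since the work of Coates and Wiles \cite{CW}, a principal global use of these laws has been to bound the Mordell--Weil groups of a CM elliptic curve along its division tower. That argument needs elliptic units, which exist only over abelian extensions of the CM field. In this article we ask what can be proved over an arbitrary number field, in arbitrary dimension and in non-commutative towers (compare \cite[Question 1.1]{DT}).

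Let $F$ be a number field and $p$ a prime. By a \emph{$p$-adic Lie extension} $F_\infty/F$ we mean a Galois extension, unramified outside a finite set of places, whose group $G$ is a $p$-adic Lie group of dimension $d\geq1$. Fix an open uniform subgroup $G_0\subseteq G$ and let $F_n$ be the fixed field of $G_n:=G_0^{p^n}$, so that $[F_n:F_0]=p^{nd}$. For any abelian variety $A/F$, descent gives
\begin{equation}\label{trivial}
\rank A(F_n)=O(p^{nd}).
\end{equation}
This order of growth is attained in anticyclotomic towers (see \cite[\S1]{Gre}).

Suppose that $A$ is ordinary at $p$ and that $F_\infty$ contains the cyclotomic $\ZZ_p$-extension. Following Mazur \cite{Maz} and Harris \cite{Har}, one expects the Selmer group over $F_\infty$ to be cotorsion over the Iwasawa algebra of $G$. This property underlies the non-commutative main conjecture \cite{CFKSV}, and it improves \eqref{trivial} to $O(p^{n(d-1)})$ (see also \cite{HL}). The basic known cases concern abelian extensions of $\QQ$ or of an imaginary quadratic field \cite{Kat,Roh,Rub}. From there one can ascend to pro-$p$ extensions which are uniform and solvable, or for which a $\mu$-invariant vanishes (see, for example, \cite{HV}). For a non-commutative tower over a general number field we know of no unconditional improvement of \eqref{trivial} in the literature, even for CM elliptic curves.

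\subsection{Main results}

Let $M$ be a CM field of degree $2g$, and let $A/F$ be an abelian variety of dimension $g$ with an embedding $o_M\to\End_F(A)$. Fix an embedding $\tau:M\to\Qpb$. Let $\fp$ be the prime of $M$ which it induces, $\tb$ its composite with complex conjugation, and $E$ a finite extension of $\QQ_p$ containing $\tau(M)$. The group $G_F$ acts on the $\tau$- and $\tb$-components of $V_pA\otimes E$ by characters $\chi_\tau$ and $\chi_\tb$, whose product is $\chi_\cyc$.

We call $A$ \emph{$\fp$-ordinary} if, for each place $v\mid p$ of $F$, one of $\chi_\tau$ and $\chi_\tb$ has finite order on the inertia group at $v$. This holds for all $\fp\mid p$ if $A$ has potentially ordinary reduction above $p$. It also holds, whatever the reduction, if $M_\fp=\QQ_p$, because $A[\fp^\infty]$ then has height one.

\begin{theorem}\label{main}
Let $A$ be $\fp$-ordinary and let $F_\infty/F$ be a $p$-adic Lie extension containing $F(A[\fp^\infty])$. Then there is a constant $C$ such that
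$$\rank A(L)\leq C\,p^{-n/2}\,[L:\QQ]$$
for all $n\geq0$ and all number fields $L$ with $F_n\subseteq L\subset F_\infty$. In particular,
$$\rank A(F_n)=O\big(p^{n(d-\frac12)}\big).$$
\end{theorem}

Applying this to the simple factors over a finite extension of $F$, we obtain the following.

\begin{corollary}
Let $B/F$ be an abelian variety which has complex multiplication over $\overline F$ and potentially ordinary reduction above $p$. Then $\rank B(F_n)=O(p^{n(d-\frac12)})$ in every $p$-adic Lie extension containing $F(B[p^\infty])$.
\end{corollary}

For instance, let $A$ and $A'$ be elliptic curves over any number field $F$, where $A$ has CM by a field in which $p$ splits and $A'$ has no CM. The field $F(A[p^n],A'[p^n])$ has degree of order $p^{5n}$, and the rank of $A$ over it is $O(p^{9n/2})$.

\begin{remark}
The exponent $d-\frac12$ falls short of the expected $d-1$, and we do not prove that the Selmer group is cotorsion. We do show that the exponent $d-1$ follows from the finiteness of Tate--Shafarevich groups (Corollary \ref{sha}). Theorem \ref{main} does not cover supersingular elliptic curves, although Theorem \ref{height} below does.
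\end{remark}

The proof compares two estimates for the rank of one matrix. For a finite extension $L/F$ we define in \S\ref{sec:def} a $p$-adic height pairing
$$h_L:A(L)\times A^\vee(L)\to\Qpb,$$
which is $o_M$-bilinear through $\tb$. Put $r(L):=\dim_M A(L)\otimes\QQ$, and let $s(L)$ be the rank of the matrix of $h_L$ with respect to $M$-bases. The first estimate is our second main result.

\begin{theorem}\label{height}
For every prime $p$, every $\tau$ and every finite extension $L/F$ we have
$$s(L)\geq\frac{2\,r(L)^2}{[L:\QQ]+6\,r(L)}.$$
\end{theorem}

\begin{remark}
The use of transcendence for $p$-adic heights goes back to Bertrand \cite{Ber}, who proved the non-vanishing of the height of a single point on a CM elliptic curve. For related results on $p$-adic logarithms see \cite{Wal11,BSW}. Non-vanishing does not suffice for us, since in a non-commutative tower the multiplicity of an Artin representation in $A(F_n)$ has no a priori bound independent of its dimension. What we need from Theorem \ref{height} is its dependence on $L$: if $r(L)$ is a positive proportion of $[L:\QQ]$, then so is $s(L)$.
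\end{remark}

For the second estimate we impose the following hypothesis.
\begin{itemize}
\item[(H)] $A$ has good reduction everywhere, and at each $v\mid p$ one of $\chi_\tau$, $\chi_\tb$ is unramified.
\end{itemize}
A $\fp$-ordinary $A$ satisfies (H) over $F(A[12p^2])$, by \cite{ST} and because the two characters have torsion-free image there. Let $V$ be the $\tb$-component of $V_pA\otimes E$, and put
$$\lambda:=\log\chi_\tau:G_F\to E.$$
For a representation $N$, write $N[\varepsilon]$ for $N\otimes_EE[\varepsilon]/(\varepsilon^2)$ with the action twisted by $1+\varepsilon\lambda$. Let $S$ be a finite set of places of $F$ containing those above $p\infty$. Let $\Sigma_p(L)$ be the set of places $w\mid p$ of $L$ at which $\chi_\tb$ is unramified. For $N=V$ or $V[\varepsilon]$ we set
$$\Sel(L,N):=\ker\Big(H^1(G_{L,S},N)\to\bigoplus_{w\in\Sigma_p(L)}H^1(L_w,N)\Big).$$

\begin{theorem}[Reciprocity law]\label{rec}
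Assume {\rm(H)}. Let $x\in A(L)\otimes_{o_M,\tb}E$, and suppose that its Kummer class lies in the image of $\Sel(L,V[\varepsilon])\to\Sel(L,V)$. Then $h_L(x,Q)=0$ for all $Q\in A^\vee(L)$. Consequently
$$s(L)\leq2\dim\Sel(L,V)-\dim\Sel(L,V[\varepsilon]).$$
\end{theorem}

This is a form of the principle, due to Perrin-Riou \cite{PR}, Schneider \cite{Sch} and Mazur--Tate \cite{MT}, that universal norms lie in the kernel of the $p$-adic height. The formulation by first order deformations is that of Nekov\'a\v r \cite[\S11]{Nek}. We give a direct proof, so that no comparison of heights is needed.

\begin{proposition}\label{descent}
Assume {\rm(H)}. Let $F_\infty\supseteq F(A[\fp^\infty])$ be a $p$-adic Lie extension, unramified outside $S$, with $G=G_0$. Then there is an integer $\rho\geq0$ such that, for $N=V$ and $N=V[\varepsilon]$,
$$\dim\Sel(L,N)=\big(\rho\dim N+O(p^{-n})\big)\,[L:F],$$
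uniformly in $n$ and in the number field $F_n\subseteq L\subset F_\infty$.
\end{proposition}

These three statements imply the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Choose a finite extension $F'/F$ over which (H) holds, and choose $m$ with $F'\cap F_\infty\subseteq F_m$. Then $\Gal(F'F_\infty/F'F_m)=G_m$. Passing from $L$ to $LF'F_m$ multiplies the degree by a bounded factor and does not decrease the rank. We may therefore assume (H) and $G=G_0$.

Put $t:=r(L)/[L:\QQ]$. In the upper bound of Theorem \ref{rec} the main terms of Proposition \ref{descent} cancel. Together with Theorem \ref{height} this gives
$$\frac{2t^2}{1+6t}\leq\frac{s(L)}{[L:\QQ]}=O(p^{-n}).$$
Hence $t=O(p^{-n/2})$. Since $\rank A(L)=2g\,r(L)$, the theorem follows.
\end{proof}

Theorem \ref{height} is proved in \S\ref{sec:height}, and Theorem \ref{rec} and Proposition \ref{descent} in \S\ref{sec:rec}. Appendix \ref{app} contains the transcendence statement that we use.

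\subsection{Notation}\label{sec:not}

We write $\overline\QQ$ for the algebraic closure of $\QQ$ in $\Qpb$ and $o_L$ for the ring of integers of $L$. The group $G_{L,S}$ is the Galois group of the maximal extension of $L$ unramified outside the places above $S$. Galois cohomology is continuous, and $\kappa$ denotes a Kummer map. For an algebraic group $J/L$ and $\sigma:L\to\Qpb$, let $J^\sigma$ be the base change along $\sigma$. If $J$ is commutative, $\log$ denotes its logarithm, defined on the union of the compact subgroups of $J^\sigma(\Qpb)$.

Let $k\subseteq F$ be the reflex field, generated by the traces of the elements of $o_M$ on $\Lie A$. It is a CM field, so $F$ is totally imaginary. For $\sigma:F\to\Qpb$, the embeddings of $M$ occurring in $\Lie A^\sigma$ form a CM type. This type depends only on $\varphi=\sigma|_k$ and is denoted by $\Phi_\varphi$. It determines $\varphi$, and $\Phi_{\bar\varphi}$ is the complement of $\Phi_\varphi$. For a number field $L\supseteq k$ put
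$$\Sigma_L:=\{\sigma:L\to\Qpb\mid\tau\in\Phi_{\sigma|_k}\}.$$
Then $\Sigma_k$ is a CM type of $k$, and
\begin{equation}\label{units}
\sum_{\sigma\in\Sigma_L}\log\sigma(u)=0\qquad\text{for all }u\in o_L^\times.
\end{equation}
Indeed, taking norms reduces us to $L=k$. There $u/\bar u$ is a root of unity, so the sum equals $\frac12\log N_{k/\QQ}(u)=0$.

\section{The height pairing}\label{sec:height}

In this section we define $h_L$ and prove Theorem \ref{height}. No assumption is made on the reduction of $A$.

\subsection{Definition of the pairing}\label{sec:def}

Let $L\supseteq k$ be a number field. An abelian variety $B/L$ with an action of $o_M$ is \emph{of type $\Phi$} if, for every $\sigma:L\to\Qpb$, only embeddings in $\Phi_{\sigma|_k}$ occur in $\Lie B^\sigma$. If $B\neq0$ all of these do occur, because the multiplicities of an embedding and of its conjugate add up to $\dim B/g$. The variety $A$ is of type $\Phi$.

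Let $T:=\Hom(o_M,\GG_m)$ be the split torus with character group $o_M$. We let $o_M$ act on $B^\vee$ by the dual endomorphisms. For $Q\in B^\vee(L)$, the map $o_M\to B^\vee(L)$, $a\mapsto aQ$, defines an $o_M$-equivariant extension
$$0\to T\to J_Q\to B\to0.$$
Its pushout along a character $a\in o_M$ is the extension by $\GG_m$ with class $aQ$.

The embeddings of $M$ form an eigenbasis of $\Lie T\otimes\Qpb=\Hom(o_M,\Qpb)$. For $\sigma\in\Sigma_L$ the embedding $\tb$ does not occur in $\Lie B^\sigma$. Hence the $\tb$-eigenspace of $\Lie J_Q^\sigma$ is that of $\Lie T\otimes\Qpb$, namely $\Qpb\cdot\tb$. Projection to it is a linear form
$$\omega_\sigma:\Lie J_Q^\sigma\to\Qpb.$$

Call a point of $J_Q(L)$ \emph{bounded} if it lies in the maximal compact subgroup $J_Q(L_w)^b$ of $J_Q(L_w)$ for every finite place $w$. Every $P\in B(L)$ has a multiple $\nu P$, $\nu\geq1$, with a bounded lift $\widetilde P$. To see this, lift $P$ by Hilbert's Theorem 90. The lift is bounded at almost all places, and $T(L_w)J_Q(L_w)^b$ has finite index in $J_Q(L_w)$. Since the class number of $L$ is finite, a multiple of the lift can be made bounded by an element of $T(L)$. We define
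\begin{equation}\label{defh}
h_{B/L}(P,Q):=\frac1\nu\sum_{\sigma\in\Sigma_L}\omega_\sigma\big(\log\sigma\widetilde P\big),\qquad h_L:=h_{A/L}.
\end{equation}
Two bounded lifts differ by an element of $T(o_L)$, so this is well defined by \eqref{units}. The construction is modelled on that of \cite{MT}. Its advantage here is that the splittings $\omega_\sigma$ are algebraic.

\begin{lemma}\label{funct}\
\begin{itemize}
\item[(i)] If $f:B\to B'$ is an $o_M$-linear homomorphism of abelian varieties of type $\Phi$ over $L$, then $h_{B'/L}(fP,Q)=h_{B/L}(P,f^\vee Q)$.
\item[(ii)] The pairing $h_{B/L}$ is $o_M$-bilinear through $\tb$.
\item[(iii)] The Weil restriction $B':=\Res_{L/k}B$ is of type $\Phi$, and $h_{B'/k}=h_{B/L}$ under the identifications $B'(k)=B(L)$ and $B'^\vee(k)=B^\vee(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Homomorphisms preserve bounded points and commute with $\log$. Thus (i) follows from $J_{f^\vee Q}=f^*J_Q$.

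In (ii), linearity in $P$ holds because $\omega_\sigma\circ a=\tb(a)\omega_\sigma$. Additivity in $Q$ holds because $J_{Q+Q'}$ is the Baer sum of $J_Q$ and $J_{Q'}$. Linearity in $Q$ then follows from (i).

For (iii), note that $B'^\varphi=\prod_{\sigma|\varphi}B^\sigma$. The extension of $B'$ attached to $Q$ is the pushout of $\Res_{L/k}J_Q$ along the norm $\Res_{L/k}T\to T$. After base change along $\varphi\in\Sigma_k$ it is the pushout of $\prod_{\sigma|\varphi}J_Q^\sigma$ along the product map, and $\omega_\varphi$ pulls back to $\sum_{\sigma|\varphi}\omega_\sigma$. Now compare the two sums \eqref{defh}.
\end{proof}

\subsection{The simple case}

We call a non-zero $B/k$ of type $\Phi$ \emph{simple} if it has no $o_M$-stable abelian subvariety over $k$ other than $0$ and $B$. The same then holds for $B^\vee$.

\begin{proposition}\label{simple}
Let $B/k$ be simple of type $\Phi$. Put $r:=\dim_MB(k)\otimes\QQ$ and $\beta:=\frac12[k:\QQ]\dim B$, and let $s$ be the rank of $h_{B/k}$. Then
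$$s\geq\frac{gr^2}{\beta+3gr}.$$
\end{proposition}

We first set up the group to which Theorem \ref{wald} will be applied. Choose $M$-bases $P_1,\dots,P_r\in B(k)$ and $Q_1,\dots,Q_r\in B^\vee(k)$, and put
$$J:=J_{Q_1}\times_B\dots\times_BJ_{Q_r}.$$
Replacing the $P_i$ by multiples, we may assume that they have bounded lifts $\widetilde P_i\in J(k)$. Let $\bJ$ be the pushout of $\prod_{\varphi\in\Sigma_k}J^\varphi$ along the product map $(T^r)^{\Sigma_k}\to T^r$. This is an $o_M$-equivariant extension
$$0\to T^r\to\bJ\to\bB:=\prod_{\varphi\in\Sigma_k}B^\varphi\to0,$$
defined over $\overline\QQ$, of dimension $m=\beta+2gr$.

\begin{lemma}\label{subgroups}
Let $H'$ be a connected $o_M$-stable algebraic subgroup of $\bJ_{\mathbb{C}_p}$. Then $H'\supseteq T^r$ or $H'\subseteq T^r$.
\end{lemma}

\begin{proof}
Let $\bB_1$ be the image of $H'$ in $\bB$. The types $\Phi_\varphi$ are distinct, so the $B^\varphi$ have no common $o_M$-isogeny factor. Hence $\bB_1=\prod_\varphi B_\varphi$ for abelian subvarieties $B_\varphi\subseteq B^\varphi$.

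Suppose that $H'\not\supseteq T^r$. The characters of $T^r$ which are trivial on $H'\cap T^r$ form a non-zero $o_M$-submodule $I\subseteq o_M^r$. For $a=(a_j)\in I$ put $Q_a:=\sum_ja_jQ_j$. The pushout of $\bJ$ along $a$ is the extension of $\bB$ by $\GG_m$ with class $(\varphi Q_a)_\varphi$. The image of $H'$ splits this extension over $\bB_1$. Therefore $\varphi Q_a$ lies in the kernel of the surjection $(B^\varphi)^\vee\to B_\varphi^\vee$, for all $a\in I$ and all $\varphi$.

The points $Q_a$ form an infinite $o_M$-submodule of $B^\vee(k)$. Its Zariski closure is defined over $k$ and $o_M$-stable, so it is $B^\vee$ by simplicity. Thus $B_\varphi=0$ for all $\varphi$, which means that $H'\subseteq T^r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{simple}]
We may assume $s<r$. Let $\gamma_i\in\bJ(\overline\QQ)$ be the image of $(\varphi\widetilde P_i)_\varphi$, and let $\Gamma$ be the $o_M$-module generated by the $\gamma_i$. It has $\ZZ$-rank $2gr$ and injects into $\bB(\overline\QQ)$.

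The $\tb$-eigenspace of $\Lie\bJ$ is that of $\Lie T^r$ and has dimension $r$. Let $W$ be the sum of the other eigenspaces, which is defined over $\overline\QQ$. By \eqref{defh}, the $\tb$-component of $\log\gamma_i$ is the row $(h_{B/k}(P_i,Q_j))_j$. Hence the $\Qpb$-span $\cV$ of $W$ and $\log\Gamma$ has codimension $r-s>0$.

Theorem \ref{wald} gives a connected algebraic subgroup $H\neq\bJ$ such that
\begin{equation}\label{ineq}
(\ell+2\delta)(r-s)\leq2mc,
\end{equation}
where $\delta=\dim\bJ/H$, $c=\codim(W+\Lie H)$, and $\ell$ is the rank of the image of $\Gamma$ in $\bJ/H$. Since $\delta>0$, we have $1\leq c\leq r$.

Let $H'$ be the subgroup generated by the $aH$ with $a\in o_M$. As $o_M$ acts on $\Lie\bJ/W$ by scalars, $W+\Lie H'=W+\Lie H$. This is a proper subspace, while $W+\Lie T^r=\Lie\bJ$. So $H'$ does not contain $T^r$, and Lemma \ref{subgroups} gives $H\subseteq H'\subseteq T^r$. In particular $\ell=2gr$.

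The subtorus $H'$ is $o_M$-stable, and the $\tb$-eigenspace of its Lie algebra has dimension $r-c$. Hence $\dim H'=2g(r-c)$ and $\delta\geq\beta+2gc$. Now \eqref{ineq} and $c\leq r$ yield
$$\beta+2gr\ \geq\ \Big(\frac{\beta+gr}{c}+2g\Big)(r-s)\ \geq\ \frac{\beta+3gr}{r}\,(r-s).$$
This is the required inequality.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{height}]
Since $M$ is a separable $\QQ$-algebra, Poincar\'e reducibility holds for abelian varieties with $o_M$-action. So $\Res_{L/k}A$ is $o_M$-isogenous over $k$ to a product of simple varieties $B_i$ of type $\Phi$. Let $r_i,s_i,\beta_i$ be their invariants. By Lemma \ref{funct} the pairing $h_L$ is, after tensoring with $\QQ$, the orthogonal sum of the $h_{B_i/k}$. Therefore
$$\sum_ir_i=r(L),\qquad\sum_is_i=s(L),\qquad\sum_i\beta_i=\tfrac12\,g\,[L:\QQ].$$
Proposition \ref{simple} and the Cauchy--Schwarz inequality give
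$$s(L)\geq\sum_i\frac{gr_i^2}{\beta_i+3gr_i}\geq\frac{g\,r(L)^2}{\frac12g[L:\QQ]+3g\,r(L)},$$
as claimed.
\end{proof}

\section{The reciprocity law and descent}\label{sec:rec}

In this section we assume (H) and prove Theorem \ref{rec} and Proposition \ref{descent}. For a finitely generated or profinite $o_M$-module $X$, we write $X_\tb$ for the tensor product of its pro-$p$ completion with $E$ over $o_M\otimes\ZZ_p$, taken through $\tb$. This operation is exact.

\subsection{Local preliminaries}

Let $L/F$ be finite and let $w$ be a finite place of $L$, with valuation ring $o_w$. Put $U_w:=\widehat{o_w^\times}\otimes_{\ZZ_p}E$, where the hat denotes pro-$p$ completion.

\begin{lemma}\label{local}\
\begin{itemize}
\item[(i)] We have $H^0(L_w,V)=H^2(L_w,V)=0$. If $w\nmid p$, then $H^1(L_w,V[\varepsilon])=0$.
\item[(ii)] An embedding $\sigma:L\to\Qpb$ lies in $\Sigma_L$ if and only if it induces a place in $\Sigma_p(L)$.
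\item[(iii)] If $w\in\Sigma_p(L)$ or $w\nmid p$, then $A(o_w)_\tb=0$.
\item[(iv)] For $u\in U_w$ we have, with a sign depending only on conventions,
$$\inv_w(\lambda\cup\kappa(u))=\begin{cases}\pm\Tr_{L_w/\QQ_p}\log u&\text{if }w\in\Sigma_p(L),\\0&\text{otherwise.}\end{cases}$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The groups $A(L_w)$ and $A^\vee(L_w)$ have finite torsion. Now use local duality and the Euler characteristic formula.

(ii) Let $\sigma$ induce $w$. If $\chi_\tb$ is unramified at $w$, then $A[\bar\fp^\infty]$ is \'etale over $o_w$, so $\tb$ does not occur in $\Lie A^\sigma$. Otherwise $\chi_\tau$ is unramified, and $\tau$ does not occur.

(iii) For $w\nmid p$ the pro-$p$ completion of $A(o_w)$ is finite. For $w\mid p$ the logarithm identifies it, after inverting $p$, with $\Lie A_{L_w}$, and we use (ii).

(iv) An unramified character pairs trivially with units, and $\lambda$ is unramified outside $\Sigma_p(L)$. For $w\in\Sigma_p(L)$ the difference $\lambda-\log\chi_\cyc$ is unramified. So the formula is the reciprocity law for the multiplicative group, see \cite[\S1.4 and \S C.1]{SV}.
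\end{proof}

By (iii), the Kummer map sends $A(L)_\tb$ into $\Sel(L,V)$. By (i), the map $H^1(V)\to H^1(V[\varepsilon])$ induced by $\varepsilon$ is injective both globally and locally. Hence we have an exact sequence
\begin{equation}\label{selseq}
0\to\Sel(L,V)\to\Sel(L,V[\varepsilon])\to\Sel(L,V).
\end{equation}

\subsection{The reciprocity law}

\begin{proof}[Proof of Theorem \ref{rec}]
By \eqref{selseq}, the image of $\Sel(L,V[\varepsilon])$ in $\Sel(L,V)$ has codimension $2\dim\Sel(L,V)-\dim\Sel(L,V[\varepsilon])$. So the second assertion follows from the first.

Let $\xi\in\Sel(L,V[\varepsilon])$ lift $\kappa(x)$, and let $Q\in A^\vee(L)$. As $A$ has good reduction everywhere, $J:=J_Q$ extends to an extension of an abelian scheme by $T$ over $o_L$, and the points of $J(o_L)$ are the bounded ones. Choose a lift $y\in J(o_L)_\tb$ of $x$. The $\tb$-component $V_J$ of $V_pJ\otimes E$ sits in an exact sequence of $G_{L,S}$-representations
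$$0\to E(1)\to V_J\to V\to0.$$
Put $N:=V_J[\varepsilon]/\varepsilon E(1)$. There are exact sequences
\begin{gather}
0\to N\to V_J\oplus V[\varepsilon]\to V\to0,\label{N1}\\
0\to E(1)\xrightarrow{\ \varepsilon\ }V_J[\varepsilon]\to N\to0,\label{N2}
\end{gather}
where the last map in \eqref{N1} is the difference of the two projections. By Lemma \ref{local}(i) and \eqref{N1}, the group $H^1(N)$ is the fibre product of $H^1(V_J)$ and $H^1(V[\varepsilon])$ over $H^1(V)$, both globally and locally. So $(\kappa(y),\xi)$ defines a class $\eta\in H^1(G_{L,S},N)$. Let $z\in H^2(G_{L,S},E(1))$ be its image under the connecting map of \eqref{N2}.

We claim that for each finite place $w$ above $S$ there is $u_w\in U_w$ with
\begin{equation}\label{zw}
z_w=\lambda\cup\kappa(u_w).
\end{equation}
Note that cup product with $\lambda$ is the connecting map of
\begin{equation}\label{N3}
0\to E(1)\xrightarrow{\ \varepsilon\ }E(1)[\varepsilon]\to E(1)\to0.
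\end{equation}

Suppose first that $w\in\Sigma_p(L)$ or $w\nmid p$. By Lemma \ref{local}(iii), the image of $y$ in $J(o_w)_\tb$ is an element $u_w$ of $T(o_w)_\tb=U_w$. Moreover $\xi_w=0$, by the definition of the Selmer group or by Lemma \ref{local}(i). Hence $\eta_w$ is the image of $\kappa(u_w)$ under $E(1)\to N$. Since \eqref{N3} maps to \eqref{N2}, we obtain \eqref{zw}.

Suppose next that $w\mid p$ and $w\notin\Sigma_p(L)$. Then $V(-1)=E(\chi_\tau^{-1})$ is unramified at $w$. So $V_J(-1)$ is crystalline with all Hodge--Tate weights zero, and hence unramified. Its two Frobenius eigenvalues are distinct because $H^2(L_w,V)=0$. There is thus a $G_{L_w}$-equivariant retraction $\mathrm{pr}:V_J\to E(1)$. It induces a map from \eqref{N2} to \eqref{N3}, whence $z_w=\lambda\cup\mathrm{pr}(\kappa(y)_w)$. The Kummer class of a point of $J(o_w)$ is crystalline, since it comes from the $p$-divisible group of a $1$-motive over $o_w$. So $\mathrm{pr}(\kappa(y)_w)$ lies in $H^1_f(L_w,E(1))=\kappa(U_w)$ (see \cite[\S3]{BK}). This proves \eqref{zw}.

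The local invariants of $z$ add up to zero. By \eqref{zw} and Lemma \ref{local}(iv) and (ii), we conclude that
$$0=\sum_{w\in\Sigma_p(L)}\Tr_{L_w/\QQ_p}\log u_w=\sum_{\sigma\in\Sigma_L}\omega_\sigma(\log\sigma y)=h_L(x,Q),$$
which completes the proof.
\end{proof}

\subsection{Descent}

Let $F_\infty$ be as in Proposition \ref{descent}, so that $G$ is uniform. Let $\FF$ be the residue field of $E$. The ring $\Lambda:=o_E[[G]]$ is a noetherian local domain, and we measure ranks over its skew field of fractions.

Let $U$ be a finite free $o_E$-module with a continuous $G$-action, and let $H\subseteq G_n$ be an open subgroup. We put
$$Y:=o_E[G/H]\otimes_{o_E}U$$
and regard it as a right $\Lambda$-module by $y\cdot\gamma=\gamma^{-1}y$. The next lemma is a variant of a theorem of Harris \cite{Har}.

\begin{lemma}\label{harris}
For a finitely generated left $\Lambda$-module $X$ we have
$$\dim_E(Y\otimes_\Lambda X)[1/p]=\big(\rank_\Lambda X+O(p^{-n})\big)\rank_{o_E}Y,$$
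where the implied constant depends only on $X$.
\end{lemma}

\begin{proof}
Put $a:=\rank_\Lambda X$. There are maps $\Lambda^a\to X$ and $X\to\Lambda^a$ with torsion cokernels. By right exactness, it suffices to treat torsion modules, and then $X=\Lambda/\Lambda f$ with $f\neq0$. As $p$ is inverted, we may assume that $f$ has non-zero image in $\FF[[G]]$. It is then enough to bound $\dim_\FF\overline Y/\overline Yf$, where $\overline Y:=Y\otimes\FF$.

Since $G$ is pro-$p$, the module $\overline Y$ is a successive extension of copies of $\FF[G/G_n]$. So we must show that
$$\dim_\FF\FF[G/G_n]/\FF[G/G_n]f=O(p^{n(d-1)}).$$
The graded ring of $\FF[[G]]$ for its maximal ideal is $\FF[X_1,\dots,X_d]$, where $X_i$ is the symbol of $\gamma_i-1$ for generators $\gamma_i$ of $G$ \cite[Thm.\ 7.24]{DDMS}. The dimension in question is therefore at most that of
$$\FF[X_1,\dots,X_d]/(X_1^{p^n},\dots,X_d^{p^n},\mathrm{gr}f).$$
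Let $X^\alpha$ be the lexicographically leading monomial of $\mathrm{gr}f$. This quotient is spanned by the monomials with all exponents $<p^n$ which are not divisible by $X^\alpha$. There are at most $|\alpha|\,p^{n(d-1)}$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Choose a lattice $V^\circ\subset V$. Let $G_{F,S}$ act on $\mathbb{T}:=\Lambda\otimes_{o_E}V^\circ$ by $\gamma(a\otimes t)=a\gamma^{-1}\otimes\gamma t$, and put
$$C:=\mathrm{Cone}\Big(R\Gamma(G_{F,S},\mathbb{T})\to\bigoplus_{v\in\Sigma_p(F)}R\Gamma(F_v,\mathbb{T})\Big)[-1].$$
The groups involved have finite $p$-cohomological dimension, since $F$ is totally imaginary, and finite cohomology on finite $p$-primary modules. By \cite[Prop.\ 1.6.5]{FK}, the complex $C$ is perfect over $\Lambda$, and $Y\otimes^{\mathbb L}_\Lambda C$ is the analogous complex for $Y\otimes_\Lambda\mathbb{T}=Y\otimes_{o_E}V^\circ$. We represent $C$ by a bounded complex $(C^i,\partial^i)$ of finite free modules.

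Since $F_\infty$ contains $F(A[\fp^\infty])$, the character $\lambda$ factors through $G$. So each of $N=V$ and $N=V[\varepsilon]$ has the form $U\otimes V$ with $U$ as above. Take $H=\Gal(F_\infty/L)$. Shapiro's lemma and the vanishing of the local $H^0$ give
$$\Sel(L,N)=H^1(Y\otimes_\Lambda C)[1/p].$$
Writing $|X|$ for $\dim_E(Y\otimes_\Lambda X)[1/p]$, the dimension of this space is
$$|\coker\partial^0|+|\coker\partial^1|-|C^2|.$$
We have $\rank_{o_E}Y=[L:F]\dim N$. Lemma \ref{harris} now gives the assertion with $\rho=\rank_\Lambda H^1(C)$.
\end{proof}

\begin{corollary}\label{sha}
In the situation of Proposition \ref{descent}, the $\bar\fp$-primary part of the Tate--Shafarevich group of $A/F_n$ has $o_{M,\bar\fp}$-corank $\rho\,p^{nd}+O(p^{n(d-\frac12)})$. If it is finite for infinitely many $n$, then $\rho=0$ and $\rank A(F_n)=O(p^{n(d-1)})$.
\end{corollary}

\begin{proof}
At a place $w\mid p$ outside $\Sigma_p(L)$, both $A(o_w)_\tb$ and $H^1(L_w,V)$ have dimension $[L_w:\QQ_p]$. With Lemma \ref{local}, this shows that $\Sel(L,V)$ is the usual Selmer group, defined by the local Kummer images. So the corank in question is $\dim\Sel(F_n,V)-r(F_n)$. Both claims now follow from Proposition \ref{descent} and Theorem \ref{main}.
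\end{proof}

\appendix

\section{The algebraic subgroup theorem}\label{app}

\subsection{Statement}

The following is a $p$-adic form of a theorem of Waldschmidt \cite[Thm.\ 4.1]{Wal88}. We include a proof, by his method, of the exact statement used above.

\begin{theorem}\label{wald}
Let $\bJ$ be a semi-abelian variety of dimension $m$ over $\overline\QQ$. Let $\Gamma\subset\bJ(\overline\QQ)$ be a finitely generated group contained in a compact subgroup of $\bJ(\Qpb)$, and let $W\subseteq\Lie\bJ$ be a $\overline\QQ$-subspace. Suppose that $W$ and $\log\Gamma$ lie in a $\Qpb$-subspace $\cV$ of dimension $e<m$. Then there is a connected algebraic subgroup $H\subsetneq\bJ_{\mathbb{C}_p}$ such that
$$(\ell+2\delta)(m-e)\leq2mc,$$
where $\delta=\dim\bJ/H$, $c=\codim(W+\Lie H)$, and $\ell$ is the rank of the image of $\Gamma$ in $\bJ/H$.
\end{theorem}

Embed $\bJ$ in a projective space $\mathbb{P}^N$ as in \cite{Ser}, with origin $(1:0:\dots:0)$. For fixed generators $\gamma_i$ of $\Gamma$ and $R\geq1$, put $\Gamma(R):=\{\sum a_i\gamma_i\mid0\leq a_i\leq R\}$. We use two known facts.
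\begin{itemize}
\item[(a)] The points of $\Gamma(R)$ have logarithmic Weil height $O(R^2)$ \cite{Ser}.
\item[(b)] (Philippon's zero estimate \cite[Thm.\ 2.1]{Phi}.) Suppose that a form of degree $D$ is not identically zero on $\bJ$, and vanishes to order $>mK$ along $W$ at every point of $\Gamma(mR)$. Then there is a connected algebraic subgroup $H\neq\bJ$ with
$$K^{\delta-c}R^\ell\leq C_0D^\delta,$$
where $C_0$ depends only on $\bJ$ and its embedding.
\end{itemize}

\subsection{Proof of Theorem \ref{wald}}

If $e=0$ we take $H=0$, so assume $e\geq1$. Let $k_1$ be a number field over which $\bJ$, its embedding, $\Gamma$ and $W$ are defined. Let $E_1\supseteq k_1$ be a finite extension of $\QQ_p$ over which $\cV$ is defined.

Near the origin, write the exponential map as $y(z)=(1:y_1(z):\dots:y_N(z))$. Choose a lattice $\mathcal{L}\simeq o_{E_1}^e$ spanning $\cV$, so small that in its coordinates all coefficients of degree $j$ of the $y_i$ are divisible by $p^j$. Replacing $\Gamma$ by a subgroup of finite index, we may assume $\Gamma\subseteq\exp\mathcal{L}$. Choose a $k_1$-rational basis $\partial_1,\partial_2,\dots$ of $W$ inside $\mathcal{L}$. For a large real number $X$ put
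$$X':=\lceil X\log X\rceil,\quad D:=\lceil X^{e/m}\log^2X\rceil,\quad K:=\lfloor X/\log X\rfloor,\quad R:=\lfloor(X/D)^{1/2}\rfloor.$$
All implied constants are independent of $X$.

\smallskip
\emph{The auxiliary form.} There are $\gg D^m$ monomials of degree $D$ which are linearly independent on $\bJ$. Consider their linear combinations $f$ with integer coefficients in $[0,\exp X]$. The logarithm of their number is $\gg X^{e+1}\log^{2m}X$. Modulo $p^{X'}$, the power series $f(y(z))$ on $\mathcal{L}$ is determined by its coefficients of degree $<X'$. So the logarithm of the number of its possible reductions is $O(X^{e+1}\log^{e+1}X)$. As $2m>e+1$, two of the forms have the same reduction. Their difference is a form $f$ of degree $D$, non-zero on $\bJ$, with integer coefficients of size at most $\exp X$, such that
\begin{equation}\label{small}
f(y(z))\equiv0\pmod{p^{X'}}\quad\text{as a power series on }\mathcal{L}.
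\end{equation}

\emph{Vanishing.} Fix finitely many tuples $\mathcal{A}=(\mathcal{A}_0,\dots,\mathcal{A}_N)$ of bihomogeneous polynomials over $o_{k_1}$ which represent the addition law on the members of an open covering of $\bJ\times\bJ$. For $\gamma\in\Gamma(mR)$, written with first coordinate $1$, choose a tuple valid at $(\gamma,0)$ and put $f_\gamma(y):=f(\mathcal{A}(\gamma,y))$. Then
$$f_\gamma(y(z))=\mathcal{A}_0(\gamma,y(z))^D\,f(y(\log\gamma+z)),\qquad\mathcal{A}_0(\gamma,y(0))\neq0.$$
The first factor has integral coefficients on $\mathcal{L}$, and $\log\gamma\in\mathcal{L}$. By \eqref{small}, every derivative $\theta:=(\partial^jf_\gamma)(0)\in k_1$ along $W$ is therefore divisible by $p^{X'}$ in $o_{E_1}$.

By (a), the polynomial $f_\gamma$ has degree $O(D)$, and its coefficient vector has height $O(X+DR^2)=O(X)$. The $\partial_i$ are derivations of the coordinate ring of an affine neighbourhood of the origin, so they act by fixed polynomials on fixed generators. Each differentiation thus raises the degree by $O(1)$ and the height by $O(\log(D+K))$. For $|j|\leq mK$ the height of $\theta$ is accordingly
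$$O\big(X+(D+K)\log(D+K)\big)=O(X).$$
By the product formula, a non-zero element of $k_1$ of height $O(X)$ has $p$-adic valuation $O(X)$. Hence $\theta=0$ once $X$ is large. In other words, $f$ vanishes to order $>mK$ along $W$ on $\Gamma(mR)$.

\smallskip
\emph{Conclusion.} By (b) there is a subgroup $H$, depending on $X$, with $K^{\delta-c}R^\ell\leq C_0D^\delta$. Only finitely many triples $(\delta,c,\ell)$ are possible, so one of them occurs for arbitrarily large $X$. Comparing the exponents of $X$ gives
$$\delta-c+\frac{\ell(m-e)}{2m}\leq\frac{\delta e}{m},$$
which is the asserted inequality. \qed

\begin{thebibliography}{CFKSV}
\bibitem[Ber]{Ber} D.~Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982, 1--11.
\bibitem[BK]{BK} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.
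\bibitem[BSW]{BSW} A.~Burungale, C.~Skinner, X.~Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.
\bibitem[CFKSV]{CFKSV} J.~Coates, T.~Fukaya, K.~Kato, R.~Sujatha, O.~Venjakob, \emph{The $\mathrm{GL}_2$ main conjecture for elliptic curves without complex multiplication}, Publ. Math. IH\'ES 101 (2005), 163--208.
\bibitem[CW]{CW} J.~Coates, A.~Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. 39 (1977), 223--251.
\bibitem[DT]{DT} H.~Darmon, Y.~Tian, \emph{Heegner points over towers of Kummer extensions}, Canad. J. Math. 62 (2010), 1060--1081.
\bibitem[DDMS]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann, D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem[FK]{FK} T.~Fukaya, K.~Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser. 2, 219 (2006), 1--85.
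\bibitem[Gre]{Gre} R.~Greenberg, \emph{Introduction to Iwasawa theory for elliptic curves}, Arithmetic algebraic geometry (Park City, 1999), Amer. Math. Soc., 2001, 407--464.
\bibitem[HV]{HV} Y.~Hachimori, O.~Venjakob, \emph{Completely faithful Selmer groups over Kummer extensions}, Doc. Math., Extra Volume Kato (2003), 443--478.
\bibitem[Har]{Har} M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979), 177--245; correction, ibid. 121 (2000), 105--108.
\bibitem[HL]{HL} P.-C.~Hung, M.~F.~Lim, \emph{On the growth of Mordell--Weil ranks in $p$-adic Lie extensions}, Asian J. Math. 24 (2020), 549--570.
\bibitem[Kat]{Kat} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.
\bibitem[Maz]{Maz} B.~Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972), 183--266.
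\bibitem[MT]{MT} B.~Mazur, J.~Tate, \emph{Canonical height pairings via biextensions}, Arithmetic and Geometry I, Birkh\"auser, 1983, 195--237.
\bibitem[Nek]{Nek} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Descente infinie et hauteur $p$-adique sur les courbes elliptiques \`a multiplication complexe}, Invent. Math. 70 (1983), 369--398.
\bibitem[Phi]{Phi} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata, ibid. 115 (1987), 397--398.
\bibitem[Roh]{Roh} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.
\bibitem[Rub]{Rub} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. 103 (1991), 25--68.
\bibitem[SV]{SV} T.~Sano, O.~Venjakob, \emph{On Lubin-Tate regulator maps and Kato's explicit reciprocity law}, arXiv preprint, 2024.
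\bibitem[Sch]{Sch} P.~Schneider, \emph{$p$-adic height pairings II}, Invent. Math. 79 (1985), 329--374.
\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Quelques propri\'et\'es des groupes alg\'ebriques commutatifs}, Appendix II in: M.~Waldschmidt, Nombres transcendants et groupes alg\'ebriques, Ast\'erisque 69--70 (1979).
\bibitem[ST]{ST} J.-P.~Serre, J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.
\bibitem[Wal88]{Wal88} M.~Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, New advances in transcendence theory, Cambridge Univ. Press, 1988, 375--398.
\bibitem[Wal11]{Wal11} M.~Waldschmidt, \emph{On the $p$-adic closure of a subgroup of rational points on an Abelian variety}, Afr. Mat. 22 (2011), 79--89.
\end{thebibliography}

\end{document}
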